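\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ze}{\zeta}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Pure phases of the anisotropic quantum Heisenberg model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The periodic Gibbs states of the Ising ferromagnet are known to be mixtures of two pure phases. We prove the corresponding statement for quantum Heisenberg models with an easy axis, for every spin, dimension and temperature, including zero temperature. The anisotropy may be arbitrarily weak and a transverse field is allowed. It follows that these models have no latent heat. For the easy-axis XXZ antiferromagnet and the anisotropic XY model in dimension at least three, we deduce that the order parameter is continuous and vanishes at the critical point. In place of correlation inequalities, the proof uses an extension of the Lee--Yang theorem to systems with local defects of arbitrary sign.
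\end{abstract}
\maketitle

\section{Introduction}

Once a lattice model is known to have a phase transition, the next problem is to find all its phases. For the Ising ferromagnet this took several decades. Lebowitz and Martin-L\"of \cite{lm} proved uniqueness of the Gibbs state when there is no spontaneous magnetization. Lebowitz \cite{le} showed that, outside a countable set of temperatures, the only translation invariant pure phases are the plus and minus states. In general dimension, the exceptional temperatures were removed by Bodineau \cite{bo} and, at the critical point, by Aizenman, Duminil-Copin and Sidoravicius \cite{ads}. A unified proof was given by Raoufi \cite{ra}. All of these papers depend on correlation inequalities or on random currents.

We will solve the same problem for the quantum spin systems on $\Z^d$ with formal Hamiltonian
\begin{equation}\label{H}
H=-\sum_{\{x,y\}}\sum_{i=1}^3J^i_{x-y}S^i_xS^i_y-\sum_x\left(\Gamma^1S^1_x+\Gamma^2S^2_x\right).
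\end{equation}
Here $S^i_x$ are spin operators of any spin $S$, and the first sum is over pairs of distinct sites. The parameters are real, $J^i_x=J^i_{-x}$, and $J_x^i=0$ for $\|x\|_\infty>R$. We assume that the third axis is an easy axis, in the sense that
\begin{equation}\label{easy}
J^3_x\geq\max(|J^1_x|,|J^2_x|),\quad\text{with strict inequality when }\|x\|_1=1.
\end{equation}
After relabelling the axes and rotating one sublattice, this covers every nearest neighbour XYZ model in which one coupling is strictly largest in modulus. In particular, it covers both the ferromagnetic and the antiferromagnetic XXZ model with anisotropy $\Delta>1$.

One expects such a system to have at most two periodic pure phases, exchanged by reversing $S^3$. Our main result, Theorem \ref{main}, is that this is true at every temperature. No transverse, nematic or valence bond order can therefore occur, and an ordered phase never coexists with a disordered one.

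Let us describe what was known. Kennedy \cite{ke} proved long-range order for the XXZ ferromagnet with any anisotropy at low temperature. Quantum Pirogov--Sinai theory \cite{bku,dff} gives the low temperature phase diagram of small perturbations of the Ising model. Reflection positivity \cite{dls,bu} gives long-range order for certain signs of the couplings, but does not count the phases. For the spin $\frac12$ Ising model in a transverse field there is a random current representation, which Bj\"ornberg \cite{bj} used to show that the critical magnetization vanishes. In one dimension there are detailed results on the ground states of particular chains, cf.~\cite{kn,adw,ta}. As far as we know, the phases of the XXZ model in dimension $d\geq 2$ have not been determined at intermediate temperatures, even for $S=\frac12$. The classical arguments do not carry over, since the second Griffiths inequality fails for quantum Heisenberg interactions \cite{hs}.

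What does carry over is the Lee--Yang theorem, by the work of Asano \cite{as} and of Suzuki and Fisher \cite{sf}. It has recently been studied in the language of tensor networks \cite{wbgl} and used to prove spectral gaps in a non-zero field \cite{rt,bglw}. The idea of locating Lee--Yang zeros of a perturbed system in order to study equilibrium states goes back to Ruelle \cite{r1}. To reach zero field, we need perturbations of the same order of magnitude as the field, and for one particular perturbation we need no restriction on the field at all. This cannot be achieved term by term in the Hamiltonian. For instance, a Hermitian generator of a semigroup of Lee--Yang tensors contains no interaction between three or more spins \cite{we}. We show that the anisotropy nevertheless leaves room for any local perturbation, provided that it is suitably spread out over a short interval of imaginary time.

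The paper is organized as follows. In \S 2 we state the main theorem and review Lee--Yang tensors. In \S 3 we prove an inequality describing what happens when one gate is removed from a network. This is iterated in \S 4 to give a Lee--Yang theorem for systems with defects, Proposition \ref{ly}. In \S 5 we compare the defects with ordinary perturbations of the Hamiltonian. The main theorem is proved in \S 6, and its consequences for the order of the transition in \S 7. A lemma on the pressure is deferred to Appendix 1.

\section{Preliminaries}

\subsection{Equilibrium states}\label{sseq}
Fix $0<\beta\leq\infty$. For a periodic state $\om$ of the infinite system, let $e(\om)$, $s(\om)$ and $m(\om)$ be the mean energy, the mean entropy and the mean value of $S^3_x$ per site. We call $\om$ an \emph{equilibrium state} if it minimizes $e-\beta^{-1}s$ among periodic states. These are the periodic KMS states if $\beta<\infty$, and the periodic ground states if $\beta=\infty$.

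Let $\cG_\ell$ be the set of equilibrium states invariant under $\ell\Z^d$. It is non-empty, convex and compact, and its extreme points are ergodic under $\ell\Z^d$. In an ergodic state, the variance of the mean magnetization of a large cube tends to zero. For these facts and for the variational principle we refer to \cite[\S\S 4.3, 6.2]{br}.

Averaging over translations preserves $e$, $s$ and $m$. Hence $m$ attains a maximum $m^\ast$ on the set of all equilibrium states, and does so in $\cG_1$. This is the spontaneous magnetization. Let $\theta$ be the linear anti-automorphism which fixes $S^1_x$ and $S_x^2$ and reverses $S^3_x$. Then $\om\mapsto\om\circ\theta$ preserves $\cG_\ell$ and reverses $m$, so $|m|\leq m^\ast$ on $\cG_\ell$.

\begin{theorem}\label{main}
Assume \eqref{easy}. For any $d\geq1$, any spin $S$ and any $0<\beta\leq\infty$, there is a unique equilibrium state $\om^+$ with $m(\om^+)=m^\ast$. It is translation invariant, and every equilibrium state is a convex combination of $\om^+$ and $\om^-=\om^+\circ\theta$. In particular, the equilibrium state is unique if and only if $m^\ast=0$.
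\end{theorem}

\begin{remark}
The strict inequality in \eqref{easy} is needed, since a continuous symmetry may be broken without it \cite{dls}. Periodicity is also needed, because of interface states such as those in \cite{kn}.
\end{remark}

\subsection{Lee--Yang tensors}\label{sslt}
A \emph{tensor} is an array $f=(f_\alpha)$, $\alpha\in\{0,1\}^k$. We call the $k$ indices its \emph{legs} and identify $f$ with the polynomial $\sum f_\alpha z^\alpha$, using the same letter for a leg and its variable. An operator on $k$ qubits is a tensor with $2k$ legs, in the basis where the Pauli matrix $\si^3$ is $\operatorname{diag}(1,-1)$. To \emph{contract} two legs is to set the two indices equal and sum.

Let $\cL$ be the class of tensors which either have no zeros in the open unit polydisc or vanish identically. It is closed under products in disjoint variables and under the action of a matrix in $\mathrm{SU}(1,1)$ on one leg. By Hurwitz's theorem, it is closed under limits and under fixing a variable in the closed disc.

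Asano's observation \cite{as} is that $\cL$ is also closed under contraction. Indeed, if $f_{00}+f_{10}a+f_{01}b+f_{11}ab$ has no zeros in the bidisc, then putting $a=b$ gives $|f_{11}|\leq|f_{00}|$. Thus $f_{00}+rf_{11}\neq0$ for $0<r<1$, and we may let $r\to1$. The same arguments apply to tensors depending holomorphically on a parameter in a connected open set $\Omega$, the alternative ``no zeros or identically zero'' then referring to the product of the polydisc and $\Omega$.

Write $f^\dagger_\alpha=\overline{f_{\mathbf 1-\alpha}}$, where $\mathbf 1=(1,\dots,1)$, and call $f$ \emph{symmetric} if $f=f^\dagger$. The operation $\dagger$ commutes with products, contractions and the action of $\mathrm{SU}(1,1)$. On the unit torus, $f^\dagger(z)=z_1\dotsm z_k\overline{f(z)}$. If $f$ has no zeros in the open polydisc, then $|f^\dagger|\leq|f|$ there, as one sees by applying the maximum principle to $f(rz)$ and letting $r\to1$. This gives a criterion of Ruelle \cite{r2}: if $w$ is a new variable, then
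\begin{equation}\label{ru}
f\in\cL\quad\Longrightarrow\quad f+wf^\dagger\in\cL.
\end{equation}

\subsection{Reduction to qubits}\label{ssq}
We replace each spin by $2S$ qubits and write $S^i_x=\frac12\sum_{k=1}^{2S}\si^i_{x,k}$. The spin space is the range of the projection $\Pi$ which symmetrizes at each site. Formula \eqref{H} now defines an operator on the qubits commuting with $\Pi$.

Consider the four two-qubit operators
$$E_{\pm\pm}=\tfrac12\left(1\pm\si^1\otimes\si^1\pm\si^2\otimes\si^2+\si^3\otimes\si^3\right),$$
with independent signs. Here $E_{++}$ is the transposition, whereas $E_{+-}$ joins the two incoming legs to each other and the two outgoing legs to each other. The other two are obtained from these by conjugating either qubit with $\si^3$. By \eqref{easy}, after discarding an additive constant, $-H$ is a sum of \emph{terms} of three kinds:
$$\lambda E_{\pm\pm},\qquad \lambda\,\si^3\otimes\si^3,\qquad G=\tfrac12(\Gamma^1\si^1+\Gamma^2\si^2),$$
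with coefficients $\lambda\geq0$. Moreover, there is $\kappa>0$ such that any two qubits at neighbouring sites share a term of the second kind with $\lambda\geq\kappa$.

The corresponding \emph{gates} are $1+tE_{\pm\pm}$, the \emph{Ising gate} $1+t\si^3\otimes\si^3$, and $e^{tG}$, where $0\leq t\leq1$. They are symmetric, and they belong to $\cL$ \cite{as,sf}. We recall why. The polynomial of $1+tE_{++}$ is
$$(1+z_1w_1)(1+z_2w_2)+t(1+z_1w_2)(1+z_2w_1).$$
It does not vanish, because $z\mapsto(1+zw_1)/(1+zw_2)$ maps the disc onto a convex set not containing $0$. The other $E_{\pm\pm}$ follow by permuting variables and changing signs. The Ising gate gives $(1+x)(1+y)+t(1-x)(1-y)$ with $x=z_1w_1$, $y=z_2w_2$, which is non-zero since $\re\frac{1+x}{1-x}>0$ and $\re\frac{1-y}{1+y}>0$. Finally, $e^{tG}\in\mathrm{SU}(1,1)$.

It follows that $e^{-tH}\in\cL$ for $t\geq0$ in any finite volume. Also $\Pi\in\cL$, since it is a limit of products of the projections $\frac12(1+E_{++})$.

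\section{Removing a gate}

For a tensor $f$ with a distinguished leg $a$, let
$$W_a(f)=\sum_{\alpha_a=0}|f_\alpha|^2-\sum_{\alpha_a=1}|f_\alpha|^2.$$
If $f=f_0+af_1$, this is the mean of $|f_0|^2-|f_1|^2$ as the other variables range over the unit torus. In particular, $W_a(f)\geq0$ for $f\in\cL$. It is a version for the disc of the Rayleigh differences of stable polynomials, cf.~\cite{bra}.

Suppose that $f$ has legs $a,b,c$, and possibly others, and let $g$ be a two-qubit operator. Contract $a$ with one of the two legs of $g$ belonging to the first qubit, and $b,c$ with those belonging to the second. We denote the result by $f\ast g$ and the remaining leg of $g$ by $i$. Thus $f\ast1$ is obtained by contracting $b$ with $c$.

\begin{lemma}\label{gate}
For $f\in\cL$ and $t\geq0$,
\begin{align}
W_i\left(f\ast(1+tE_{\pm\pm})\right)&\geq W_i(f\ast1),\label{g1}\\
W_i\left(f\ast(1+t\si^3\otimes\si^3)\right)&\geq W_i(f\ast1)+tW_b(f)+tW_c(f).\label{g2}
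\end{align}
\end{lemma}

\begin{proof}
By averaging over the torus, we may assume that $f=f(a,b,c)$ has no other legs. Both left-hand sides are quadratic in $t$. The coefficient of $t^2$ is non-negative, being the value of $W_i$ on a tensor in $\cL$. In \eqref{g2}, the coefficient of $t$ is
$$2\left(|f_{000}|^2+|f_{100}|^2-|f_{011}|^2-|f_{111}|^2\right)=W_b(f)+W_c(f).$$
It remains to show that the coefficient of $t$ in \eqref{g1} is non-negative. Interchanging $b$ and $c$, or changing the signs of both, we may assume that $f\ast E_{\pm\pm}$ is the contraction of $a$ with $c$. By continuity, we may also assume that $f$ has no zeros in the closed polydisc.

By \eqref{ru}, the symmetric tensor $\rho(a,j,b,c)=f+jf^\dagger$ is in $\cL$. Let $L$ be its contraction over $(b,c)$, viewed as a matrix with indices $(a,j)$. Let $L'$ be its contraction over $(a,c)$, with indices $(b,j)$. By symmetry, the left-hand side of \eqref{g1} equals $\det(L+tL')$.

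Our assumption on $f$ has two consequences. First, $f\ast1$ has no zeros in the closed disc, so $\det L>0$. Second,
\begin{equation}\label{nd}
\rho(a,j,b,0)\neq0\qquad\text{for }|a|=|j|=1,\ |b|\leq1.
\end{equation}
Indeed, when $|a|=|b|=1$ we have $|f^\dagger(a,b,0)|=|\partial_cf(a,b,0)|<|f(a,b,0)|$, and the inequality between the outer members extends to $|b|\leq1$ by the maximum principle.

Acting on $j$ by an element of $\mathrm{SU}(1,1)$ affects neither $\det(L+tL')$ nor \eqref{nd}. We may therefore assume that $L=\lambda\cdot 1$ with $\lambda>0$. We must then show that $\Tr L'\geq0$.

We are still free to act by $g\in\mathrm{SU}(1,1)$ on $a,b$ and by its inverse transpose on $j,c$, since this conjugates $L$ and $L'$ by $g$. We claim that $g$ can be chosen so that $\rho_{0001}=0$. Take
$$g=\frac1{\sqrt{1-|\ze|^2}}\begin{pmatrix}1&\ze\\ \bar\ze&1\end{pmatrix},\qquad|\ze|<1,$$
and write $\rho(\ze,-\bar\ze,b,c)=\mu_{00}+\mu_{10}b+\mu_{01}c+\mu_{11}bc$. The new value of $\rho_{0001}$ is a non-zero multiple of
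$$\Phi(\ze)=\ze(\mu_{00}-\mu_{11})+\ze^2\mu_{10}-\mu_{01},$$
which is continuous on the closed disc. Let $|\ze|=1$. Then $\mu_{00}+\mu_{11}=\lambda(1-|\ze|^2)=0$. Moreover, $|\mu_{01}|=|\mu_{10}|<|\mu_{00}|$ by symmetry and \eqref{nd}. Hence $\Phi(\ze)\neq0$. On the other hand, $\Phi(\ze)/\ze=\rho(\ze,-\bar\ze,\ze,-\bar\ze)$ is real, since $\rho$ is symmetric and the product of the four arguments is $1$. Thus $\Phi$ has winding number one on the circle, and so has a zero inside. This proves the claim.

With this choice, write $\rho(a,0,b,c)=p(a,b)+cq(a,b)$. The function $q/p$ is bounded by $1$ on the bidisc and vanishes at the origin. By Schwarz's lemma, its partial derivatives $u=\partial_a(q/p)$ and $v=\partial_b(q/p)$ at the origin satisfy $|u|+|v|\leq1$. Now $\lambda=L_{00}=p(0,0)(1+v)$ and $L'_{00}=p(0,0)(1+u)$. Consequently,
$$\lambda\Tr L'=2\lambda\re L'_{00}=2|p(0,0)|^2\re\left((1+u)(1+\bar v)\right).$$
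This is non-negative because $\arcsin|u|+\arcsin|v|\leq\pi/2$.
\end{proof}

\section{A Lee--Yang theorem for systems with defects}

\subsection{Definition of the defects}\label{ssd}
Fix an even integer $\ell>2R$. We call $Q=[0,\ell)^d\cap\Z^d$ a \emph{cell} and $Q^\circ=[R,\ell-R)^d\cap\Z^d$ its \emph{core}. Any term of $H$ which meets the core is supported in the cell. From now on, $H$ is the Hamiltonian with free boundary conditions in a cube $\Lambda$ tiled by $n$ cells. A subscript $\nu$ indicates translation to the $\nu$th cell. To treat all temperatures together, we put
$$(\beta_0,N)=(\beta,1)\ \text{ if }\beta<\infty,\qquad(\beta_0,N)=(1,n)\ \text{ if }\beta=\infty.$$

List the qubits of the core as $y_0,\dots,y_r$, with consecutive qubits at neighbouring sites. Such a list exists: take a Hamiltonian path through $Q^\circ$, split it into consecutive pairs of sites, and alternate between the two sites of each pair until their qubits are exhausted.

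A \emph{route} $\gamma$ is a sequence of times
$$-1<s_{-r}<\dots<s_{-1}<s_0=0<s_1<\dots<s_r<1.$$
Let $d\gamma$ be normalized Lebesgue measure on the set of routes. Given $\gamma$, we declare $y_0$ to be \emph{idle} during $[s_{-1},s_1]$ and $y_r$ during $[s_{-r},s_r]$. For $0<j<r$, the qubit $y_j$ is idle during $[s_j,s_{j+1}]$ and $[s_{-j-1},s_{-j}]$. These $2r$ \emph{idle segments} form a closed loop in space-time. Let $K_\gamma(s)$ be the part of $H$ consisting of the terms which involve a qubit idle at time $s$.

For $\de\in\mathbb C$, let $O[s]$ denote the operator $e^{\de sH}Oe^{-\de sH}$ carrying the label $s$. The time ordering $\mathcal T$ places larger labels to the left, and keeps factors with equal labels in the order written. For a Pauli string $B=B_0\dotsm B_r$, where $B_j\in\{1,\si^1,\si^2,\si^3\}$ acts on $y_j$, put
\begin{equation}\label{V}
V(B)=\int d\gamma\;\prod_{j=0}^rB_j[s_j]\;\exp\left(\de\int_{-1}^1K_\gamma(s)[s]\,ds\right),
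\end{equation}
an expression to be used under $\mathcal T$. Extend it linearly to all operators $U$ on the core. With $F=\exp(\xi\sum_{x\in\Lambda}S_x^3)$, we define
\begin{equation}\label{Z}
Y=\mathcal T\Big\{\prod_{\nu=1}^n\big(1+V_\nu(U)\big)\,F[0]\Big\},\qquad
\cZ(\de;\xi,U)=\Tr\left(\Pi e^{-\beta_0H}Y\right)^N.
\end{equation}
The function $\cZ$ is entire in all its arguments.

For $\de>0$, Dyson's formula gives the following interpretation. The operator $e^{-\de H}Ye^{-\de H}$ is the evolution through the imaginary time window $[-\de,\de]$, with $F$ inserted at time $0$, summed over all sets of cells carrying a defect. At a defect, the interactions of the idle qubits are switched off and $B_j$ is inserted at time $\de s_j$.

\subsection{Location of the zeros}
We call $U$ \emph{even} if it is a real linear combination of Pauli strings, each containing an even number of factors $\si^3$. No assumption is made on the signs of the coefficients.

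\begin{proposition}\label{ly}
For $0<\eta<\beta_0/2$ there is $c=c(\ell,\eta)>0$, independent of $n$, such that the following holds for $\eta/2\leq\de\leq\eta$.
\begin{itemize}
\item[(a)] If $\re\xi>0$ and $\|U\|<c(1-|e^{-\xi}|)$, then $\cZ(\de;\xi,U)\neq0$.
\item[(b)] If $U$ is even and $\|U\|<c$, then $\xi\mapsto\cZ(\de;\xi,U)$ either has no zeros in $\re\xi>0$ or vanishes identically.
\end{itemize}
\end{proposition}

\begin{proof}
We first pass to a finite network. Divide the window into $2k$ steps of length $\tau=\de/k$. In each step, replace $e^{-\tau H}$ by the product, in a fixed order, of the gates corresponding to the terms of $-\tau H$. Up to a non-zero scalar, $F$ is the product over all qubits $y$ of the \emph{field vertices} $\operatorname{diag}(1,z_y)$, with $z_y=e^{-\xi}$.

A discrete route is obtained by choosing $r$ distinct steps on each side of time $0$, so there are $\binom kr^2$ of them. We interpret $s_{\pm j}$ as the position, in the chosen step, of the Ising gate joining $y_{j-1}$ and $y_j$. At a defect, all gates touching an idle segment, including those at its ends, are replaced by the identity. We average over discrete routes instead of integrating. By the Lie--Trotter formula, the resulting partition functions tend to $\cZ$ as $k\to\infty$, locally uniformly in $\xi$ and $U$.

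Fix a cell. Let $T$ be the network formed by the gates and field vertices in the window which touch its core, contracted along the wires of the core. Its legs are the ends of these wires, the legs of the gates on qubits outside the core, and the variables $z_{y_0},\dots,z_{y_r}$, which we now regard as independent. Then $T$ is symmetric and belongs to $\cL$. Let $T_U$ be the corresponding network with the defect $V(U)$. Write $T=T_0+z_{y_0}T_1$. We claim that, for large $k$,
\begin{equation}\label{har}
|T_U|\leq C\|U\|\,|T_0|
\end{equation}
on the closed polydisc, where $C=C(\ell,\eta)$ is independent of $k$.

To prove this, fix all the variables in the closed disc. Remove the field vertex on $y_0$. Set the index of the wire arriving from the past equal to $0$, and call the end of the wire leaving towards the future the \emph{active leg}. We obtain a tensor in $\cL$ with one leg, whose component $0$ is $T_0$. Its value of $W$ is therefore at most $|T_0|^2$.

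We now move the active leg along its wire, removing each vertex that it meets, and follow the value of $W$ at the active leg. All networks which occur are in $\cL$. Removing a one-qubit gate leaves $W$ unchanged, and removing a field vertex cannot increase it. By Lemma \ref{gate}, neither can removing a two-qubit gate.

At an Ising gate, \eqref{g2} gives more: $W$ drops by at least $t(W_b+W_c)$. Each of these two summands is the value of $W$ for a network in which the active leg has \emph{jumped} to the other qubit, and is directed towards the future or the past, respectively. A jump leaves two further legs open, one on each wire. Telescoping along a wire, we find that $W$ is at least the sum, over all Ising gates ahead, of $t$ times the value of $W$ after a jump at that gate. We may omit any summands, since all are non-negative.

Apply this $2r$ times, keeping only the following jumps. The active leg passes from $y_0$ to $y_1,\dots,y_r$ at increasing positive times $s_1,\dots,s_r$. It then moves backwards along $y_r$ to a negative time $s_{-r}$, and returns through $y_{r-1},\dots,y_0$ at increasing negative times $s_{-r},\dots,s_{-1}$. None of the gates used for these jumps has been removed earlier, and each has $t\geq\kappa\tau$. Finally, we move the active leg along $y_0$ to the end whose index was set to $0$.

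At this point the network is the product of the vector $(1,0)$, on the active leg, and a tensor $T^\gamma$. The latter is obtained from $T$ by deleting the idle segments of $\gamma$ and leaving the $4r$ adjacent ends open. The final value of $W$ is thus $\|T^\gamma\|^2$, the sum of the squared moduli of its entries. We conclude that
\begin{equation}\label{sos}
|T_0|^2\geq(\kappa\tau)^{2r}\sum_\gamma\|T^\gamma\|^2.
\end{equation}

For a Pauli string $B$, the network with the defect along $\gamma$ is obtained from $T^\gamma$ by inserting a $2\times2$ matrix in each idle segment. Each of these matrices is a product of Pauli matrices and field vertices, so it has Hilbert--Schmidt norm at most $\sqrt2$. By the Cauchy--Schwarz inequality and \eqref{sos},
$$|T_B|\leq2^r\binom kr^{-2}\sum_\gamma\|T^\gamma\|\leq2^r\binom kr^{-1}\Big(\frac k{\kappa\de}\Big)^r|T_0|.$$
Since $k^r/\binom kr\to r!$, this proves \eqref{har}.

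The discretized partition function is a contraction of $nN$ copies of $T+T_U$, the remaining gates and field vertices, and $N$ copies of $\Pi e^{-(\beta_0-2\de)H}$. Take $c=1/C$. In case (a), we use $|T_1|\leq|T_0|$ to get
$$|T+T_U|\geq\left(1-|e^{-\xi}|-C\|U\|\right)|T_0|.$$
Thus $T+T_U$ is a holomorphic family in $\cL$, with parameter $(\xi,U)$ in the connected open set described in (a). By \S\ref{sslt} and Hurwitz's theorem, $\cZ$ either has no zeros in that set or vanishes identically. The second possibility is excluded because $\cZ>0$ for $U=0$ and $\xi$ real.

In case (b), $T_U$ is symmetric, since $\dagger$ fixes $\si^1$ and $\si^2$ and reverses $\si^3$. Hence $T+T_U=f+z_{y_0}f^\dagger$, where $f=T_0+T_U|_{z_{y_0}=0}$. By \eqref{har}, $f\in\cL$, so $T+T_U\in\cL$ by \eqref{ru}. We put all $z_y=e^{-\xi}$ and conclude as before.
\end{proof}

\begin{remark}
Inequality \eqref{sos} resembles the identity of Heilmann and Lieb \cite{hl} which expresses a Rayleigh difference of the matching polynomial as a sum of squares over self-avoiding paths. It is the only place where we use the strict inequality in \eqref{easy}.
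\end{remark}

\section{Comparison with perturbations of the Hamiltonian}

Let $M=\ell^{-d}\sum_{x\in Q}S^3_x$, and let $A$ be a Hermitian operator on the core which commutes with $\Pi$. For $t>0$ and $h,\ep\in\mathbb C$ we choose
\begin{equation}\label{U}
\xi=th\ell^{-d},\qquad U=e^{t(hM+\ep A)}e^{-thM}-1.
\end{equation}
Since $M$ is a sum of one-site operators, $U$ acts on the core. For $\de=0$, the operator $Y$ in \eqref{Z} reduces to
$$P=\prod_\nu e^{t(hM_\nu+\ep A_\nu)}.$$
We put
$$\phi(\de;h,\ep)=\frac1{tnN}\log\left|\frac{\cZ(\de;\xi,U)}{\Tr\Pi e^{-N\beta_0H}}\right|,\qquad
\psi(h,\ep)=\max_{\om\in\cG_\ell}\om(hM+\ep A).$$
The following form of the variational principle is proved in Appendix 1.

\begin{lemma}\label{var}
For real $h$ and $\ep$, $\ \lim_{t\downarrow0}\lim_{n\to\infty}\phi(0;h,\ep)=\psi(h,\ep)$.
\end{lemma}

Proposition \ref{ly} concerns $\de>0$, so we need to compare different values of $\de$. Below, $C$ and $\de_0$ denote positive constants which depend only on the model, $\beta$, $\ell$ and $A$. ``Small $t$'' means smaller than a threshold which is independent of $n$ and $\de$, and locally uniform in $(h,\ep)$. For small $t$ we have $\|U\|\leq2t|\ep|\|A\|\leq\frac12$.

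\begin{lemma}\label{up}
For $|\de|\leq\de_0$ and small $t$,
\begin{align}
\phi(\de;h,\ep)&\leq\|hM+\ep A\|+C|\de\ep|,&&h,\ep\in\mathbb C,\label{u1}\\
\phi(\de;h,\ep)&\leq\phi(0;h,\ep)+C|\de\ep|,&&h,\ep\in\mathbb R.\label{u2}
\end{align}
\end{lemma}

\begin{proof}
Let $O$ be supported in one cell. Its $p$-fold commutator with $H$ is a sum of operators, each supported in at most $p+1$ cells, whose norms add up to at most $C_0^pp!\|O\|$. For small $t$, conjugation by $P^{\pm1/2}$ increases the norm by a factor of at most $2$ for each cell in the support. Taking $\de_0=1/(4C_0)$ and summing the commutator series, we get
\begin{equation}\label{conj}
\|P^aO[s]P^{-a}\|\leq4\|O\|,\qquad a\in\{0,\pm\tfrac12\},\quad|s|\leq1.
\end{equation}

Give the product $O_1[s_1]\dotsm O_p[s_p]$ the weight $\prod_j4\|O_j\|$. We claim that, in \eqref{Z}, the factor $1+V_\nu(U)$ can be replaced by $(1+U_\nu)[0]+D_\nu$. Here $D_\nu$ is a sum of integrals of such products, with all $O_j$ supported in cell $\nu$ and with total weight at most $C|\de|\|U\|$.

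To see this, expand the exponential in \eqref{V}. The terms containing $K_\gamma$ have total weight $O(|\de|)$. For the remaining term, use
$$\prod_jB_j[s_j]=B[0]+\de\int_0^1\sum_js_j\,[H,B_j][us_j]\prod_{i\neq j}B_i[us_i]\,du.$$
This identity remains valid under $\mathcal T$ in the presence of the factors from other cells. Indeed, as $u$ varies, the ordering changes only when some $B_j$ passes an operator from another cell with the same label, and these commute. The claim follows by treating the cells one at a time.

Now expand the product over $\nu$. A term in which $D_\nu$ is chosen for $\nu\in I$ has the form
$$\Xi_+\prod_{\nu\in I}(1+U_\nu)^{-1}\;P\;\Xi_-,$$
where $\Xi_+$ and $\Xi_-$ are the ordered products of the factors from the $D_\nu$ with non-negative and negative labels, respectively. By \eqref{conj},
$$\|Y\|\leq\|P\|(1+Ct|\de\ep|)^n,\qquad\|P^{-1/2}YP^{-1/2}\|\leq(1+Ct|\de\ep|)^n.$$
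For $X\geq0$, H\"older's inequality gives $|\Tr(XY')^N|\leq\|Y'\|^N\Tr X^N$. With $X=\Pi e^{-\beta_0H}$ and $Y'=Y$ this yields \eqref{u1}. For real $h$ and $\ep$ we have $P>0$, and the choice $X=P^{1/2}\Pi e^{-\beta_0H}P^{1/2}$, $Y'=P^{-1/2}YP^{-1/2}$ yields \eqref{u2}.
\end{proof}

A matching lower bound is less obvious, because $\cZ$ is a sum of terms of varying sign. We obtain it for a suitable $\de$ from the fact that \eqref{u2} holds for complex $\de$.

\begin{lemma}\label{low}
Let $0<\eta\leq\de_0/2$, and let $(h_j,\ep_j)$, $1\leq j\leq p$, be real. For small $t$ and any $n$, there is $\de\in[\eta/2,\eta]$ such that
$$|\phi(\de;h_j,\ep_j)-\phi(0;h_j,\ep_j)|\leq C\eta\sum_{i=1}^p|\ep_i|,\qquad1\leq j\leq p.$$
\end{lemma}

\begin{proof}
Let $\Sigma=\sum_i|\ep_i|$. The function $v(\de)=\sum_j(\phi(\de;h_j,\ep_j)-\phi(0;h_j,\ep_j))$ is subharmonic and vanishes at $0$. By \eqref{u2}, $v\leq2C\eta\Sigma$ for $|\de|\leq2\eta$. Slit this disc along $I=[\eta/2,\eta]$, and let $\varpi>0$ be the harmonic measure of $I$ seen from $0$. By scaling, $\varpi$ is an absolute constant. Then
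$$0=v(0)\leq\varpi\max_Iv+2C\eta\Sigma,$$
so $v(\de)\geq-2C\eta\Sigma/\varpi$ for some $\de\in I$. Since the $j$th summand of $v(\de)$ is at most $C\eta|\ep_j|$, each summand satisfies the stated bound with a new constant.
\end{proof}

\section{Classification of the equilibrium states}

\subsection{States of maximal magnetization}
We first use part (a) of Proposition \ref{ly}.

\begin{proposition}\label{uniq}
There is only one equilibrium state $\om$ with $m(\om)=m^\ast$.
\end{proposition}

\begin{proof}
Let $\om$ and $\om'$ be two such states, and let $A$ be a Hermitian local observable. After translating $A$ by a common period, we can choose $\ell$ so that $\om,\om'\in\cG_\ell$ and $A$ is supported in the core. Extend $A$ by zero from the spin space of the core to its qubits. Since $M$ has expectation $m$ on $\cG_\ell$, we have $\psi(1,0)=m^\ast$, and for $\ep>0$
\begin{equation}\label{kink}
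\ep\left(\om(A)-\om'(A)\right)\leq\psi(1,\ep)+\psi(1,-\ep)-2\psi(1,0).
\end{equation}

Fix a small $\eta>0$ and take $h=1$ in \eqref{U}. For small $t$ we have $1-e^{-\xi}\geq t\ell^{-d}/2$. By Proposition \ref{ly}(a), there is $0<\ep_0\leq1$, independent of $t$ and $n$, such that $\phi(\de;1,\ep)$ is harmonic in $|\ep|<\ep_0$ for all $\de\in[\eta/2,\eta]$. By \eqref{u1} it is bounded above, uniformly in $t$, $n$ and $\de$. Its value at $\ep=0$ is $\phi(0;1,0)\geq-S$. Harnack's inequality and the interior estimates for harmonic functions now give
$$\phi(\de;1,\ep)+\phi(\de;1,-\ep)-2\phi(0;1,0)\leq C_\eta\ep^2,\qquad0<\ep<\ep_0/2,$$
with $C_\eta$ independent of $t$, $n$ and $\de$.

Choose $\de$ by applying Lemma \ref{low} to the points $(1,\pm\ep)$. By Lemma \ref{var}, the right-hand side of \eqref{kink} is then at most $C\eta\ep+C_\eta\ep^2$. Divide by $\ep$, let $\ep\to0$ and then let $\eta\to0$. This gives $\om(A)\leq\om'(A)$, and equality follows by symmetry.
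\end{proof}

We denote this state by $\om^+$. It is translation invariant. As the unique maximizer of an affine function, it is an extreme point of every $\cG_\ell$.

\subsection{Absence of other phases}
It remains to exclude pure phases with $|m|<m^\ast$. For this we add an antiferromagnetic interaction which would favour such a phase, and use part (b) of Proposition \ref{ly}.

\begin{proposition}\label{full}
If $\om$ is an extreme point of $\cG_{\ell_0}$ for some $\ell_0$, then $|m(\om)|=m^\ast$.
\end{proposition}

\begin{proof}
Let $\ell$ be a large even multiple of $\ell_0$, and take
$$\ep=1,\qquad A=-\Big(\ell^{-d}\sum_{x\in Q^\circ}S^3_x\Big)^2.$$
Then $A$ commutes with $M$, so $U=e^{tA}-1$ is even and independent of $h$. Write $\psi_\ell(h)=\psi(h,1)$ for $h>0$. We claim that $\psi_\ell$ extends to a harmonic function on $\re h>0$ which is bounded above by $S|h|+S^2$.

Let $h_1,h_2,\dots$ enumerate the positive rationals. For large $p$, put $\eta=p^{-2}$. Choose first $t$ small and then $n$ large, so that $\|U\|<c(\ell,\eta)$, so that \eqref{u1} holds for $|h|\leq p$, so that Lemma \ref{low} applies to the points $(h_j,1)$ with $j\leq p$, and so that
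$$|\phi(0;h_j,1)-\psi_\ell(h_j)|\leq1/p,\qquad j\leq p.$$
With $\de$ given by Lemma \ref{low}, the function $\phi_p(h)=\phi(\de;h,1)$ satisfies
$$|\phi_p(h_j)-\psi_\ell(h_j)|\leq C/p\quad(j\leq p),\qquad\phi_p(h)\leq S|h|+S^2+C/p\quad(|h|\leq p).$$
In particular, $\cZ$ does not vanish identically, so $\phi_p$ is harmonic in $\re h>0$ by Proposition \ref{ly}(b). By Harnack's principle, a subsequence converges locally uniformly to a harmonic function. The limit agrees with $\psi_\ell$ at the positive rationals, and hence for all $h>0$ by continuity. This proves the claim.

Since $\psi_\ell(1)\geq-S-S^2$, we may apply Harnack's principle once more. Along a subsequence $\ell\to\infty$, the extensions converge to a harmonic function $\Psi$. Note that $\|A+M^2\|=O(1/\ell)$. As $\om$ is ergodic, $\om(M^2)\to m(\om)^2$, and therefore
\begin{equation}\label{lb}
\Psi(h)\geq hm(\om)-m(\om)^2,\qquad h>0.
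\end{equation}
The same holds with $\om^+$ in place of $\om$. On the other hand, any $\om'\in\cG_\ell$ satisfies
$$\om'(hM-M^2)\leq hm(\om')-m(\om')^2\leq hm^\ast-(m^\ast)^2,\qquad h>2m^\ast.$$
Thus $\Psi(h)=hm^\ast-(m^\ast)^2$ for $h>2m^\ast$. Since $\Psi$ is real analytic, this identity holds for all $h>0$. Letting $h\to0$ in \eqref{lb} gives $m(\om)^2\geq(m^\ast)^2$.
\end{proof}

By Propositions \ref{uniq} and \ref{full} and the symmetry $\theta$, the only extreme points of $\cG_\ell$ are $\om^+$ and $\om^-$. The Krein--Milman theorem now completes the proof of Theorem \ref{main}.

\section{The order of the transition}

In this section $\beta<\infty$.

\begin{corollary}\label{heat}
Assume \eqref{easy}. If $A$ is a local observable with $\theta(A)=A$, then all equilibrium states give $A$ the same expectation, which is continuous in $\beta$. In particular, the free energy is continuously differentiable in $\beta$, so there is no latent heat. The Gibbs states on tori converge to $\frac12(\om^++\om^-)$ as the side tends to infinity.
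\end{corollary}

\begin{proof}
We have $\om^+(A)=\om^-(A)$. Continuity follows by compactness, since a limit of translation invariant equilibrium states at $\beta_k\to\beta$ is an equilibrium state at $\beta$. The one-sided derivatives of the pressure in $\beta$ are the extreme values of $-e$ on $\cG_1$, and the energy density is invariant under $\theta$. Finally, any limit point of the states on tori is an equilibrium state invariant under $\theta$.
\end{proof}

When reflection positivity is available, we can also show that the order parameter has no jump. As in \cite{ads,bj}, the additional input is the infrared bound.

\begin{corollary}\label{cont}
Let $d\geq3$ and $\Gamma^1=\Gamma^2=0$. Suppose that only nearest neighbours interact, with couplings $J^3>J^1\geq-J^2\geq0$. Then $m^\ast$ is continuous in $\beta$. At $\beta_c=\inf\{\beta:m^\ast(\beta)>0\}$ one has $m^\ast=0$, and the equilibrium state is unique.
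\end{corollary}

The case $J^2=0$ is the anisotropic XY model. The case $(J^1,J^2,J^3)=(1,-1,\Delta)$ is the XXZ antiferromagnet with one sublattice rotated, and $m^\ast$ is then its staggered magnetization.

\begin{proof}
On a torus of even side, the Fourier transform of $\langle S^3_0S^3_x\rangle$ at a non-zero momentum $k\in[-\pi,\pi]^d$ lies between $0$ and
$$b_\beta(k)=C\left(|k|^{-1}+\beta^{-1}|k|^{-2}\right),$$
where $C$ depends only on $d$, $S$ and the couplings. This is the infrared bound of Dyson, Lieb and Simon \cite{dls}; for the present couplings see \cite[\S 4]{bu}. Since $d\geq3$, the function $b_\beta$ is integrable. Passing to the limit with Corollary \ref{heat}, we obtain
$$\om^+(S_0^3S_x^3)=a+\int e^{ikx}g(k)\,\frac{dk}{(2\pi)^d},\qquad0\leq g\leq b_\beta,$$
for some constant $a$. Ergodicity of $\om^+$ gives $a=(m^\ast)^2$. With $M$ as in \S 5, it follows that
$$0\leq\om^+(M^2)-(m^\ast)^2\leq\int\Big|\ell^{-d}\sum_{x\in Q}e^{ikx}\Big|^2b_\beta(k)\,\frac{dk}{(2\pi)^d}.$$
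The right-hand side tends to zero as $\ell\to\infty$, locally uniformly in $\beta$. By Corollary \ref{heat}, $\om^+(M^2)$ is continuous in $\beta$ for each $\ell$. Hence $m^\ast$ is continuous.

We have $\beta_c>0$ by uniqueness at high temperature \cite[\S 6.2]{br}, and $\beta_c<\infty$ by the long-range order proved in \cite[\S 3]{bu}. Thus $m^\ast(\beta_c)=0$, and uniqueness follows from Theorem \ref{main}.
\end{proof}

\section*{Appendix 1. Proof of Lemma \ref{var}}

Put $X=\sum_\nu(hM_\nu+\ep A_\nu)$. This is a Hermitian operator commuting with $\Pi$, so we may take all traces in the spin space. There $\cZ(0;\xi,U)=\Tr(e^{-\beta_0H}e^{tX})^N$. We claim that, for $0<t\leq 1$,
\begin{equation}\label{gt}\tag{A.1}
\Tr e^{N(-\beta_0H+tX)}\leq\Tr\left(e^{-\beta_0H}e^{tX}\right)^N\leq e^{C't^2nN}\Tr e^{N(-\beta_0H+tX)},
\end{equation}
with $C'$ independent of $t$ and $n$.

For Hermitian matrices $B$ and $B'$ and positive integers $k$, the Araki--Lieb--Thirring inequality \cite{ar} gives $\Tr(e^{B/k}e^{B'/k})^{kN}\leq\Tr(e^Be^{B'})^N$. Letting $k\to\infty$ proves the first inequality.

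For the second, let $H_u=e^{-utX}He^{utX}$, $0\leq u\leq1$. Since each term of $H$ meets at most two cells, $H_u=H+ut[H,X]+O(t^2n)$ in norm. We have the telescoping identity
$$e^{-\beta_0H}e^{tX}=\prod_{j=0}^{k-1}e^{-\beta_0H_{j/k}/k}\,e^{tX/k},$$
with $j$ increasing from left to right. Because $[H,X]$ is anti-Hermitian, the $j$th factor equals $e^{(-\beta_0H+tX)/k}$ times an operator of norm at most $1+C't^2n/k+O(k^{-2})$. The last error may depend on $n$. Applying H\"older's inequality to the $kN$ factors and letting $k\to\infty$ gives \eqref{gt}.

By the variational principle, $(nN)^{-1}\log\Tr e^{N(-\beta_0H+tX)}$ converges as $n\to\infty$ to
$$p(t)=\max_\om\left\{t\,\om(hM+\ep A)-\ell^d\beta_0\left(e(\om)-\beta^{-1}s(\om)\right)\right\},$$
where the maximum is over all states invariant under $\ell\Z^d$. For $\beta=\infty$ the entropy term is absent, because $N\to\infty$. Restricting to $\cG_\ell$ gives $p(t)-p(0)\geq t\psi(h,\ep)$. If $\om_t$ is a maximizer for $p(t)$, then $p(t)-p(0)\leq t\,\om_t(hM+\ep A)$. By upper semicontinuity of the entropy, every limit point of $\om_t$ as $t\downarrow0$ lies in $\cG_\ell$. Hence $(p(t)-p(0))/t\to\psi(h,\ep)$. Together with \eqref{gt}, this shows that the upper and lower limits of $\phi(0;h,\ep)$ as $n\to\infty$ both tend to $\psi(h,\ep)$ as $t\downarrow0$. This is the sense in which the iterated limit in Lemma \ref{var} is understood and used. \qed

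\end{document}
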